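\documentclass[oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\renewcommand{\H}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}

\title{Sharp energy thresholds for the gradient flow in the Canham--Helfrich model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the gradient flow of the Canham--Helfrich energy at fixed area and volume. For every isoperimetric ratio and a range of spontaneous curvatures, an immersed sphere flows smoothly to an equilibrium if its energy does not exceed that of the best pair of round spheres with the same total area and volume. Apart from one borderline family of parameters, singularities occur in finite time arbitrarily close above this level. The construction also gives finite time singularities of the Willmore flow. For all parameters, we remove one of the two energy conditions in the convergence theorem of Rupp, Scharrer, and Schlierf, and prove a version for every genus.
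\end{abstract}
\maketitle

\section{Introduction}

Let $f\colon\Sigma\to\R^3$ be an immersion of a closed oriented surface with mean curvature $H=\kappa_1+\kappa_2$. Its Helfrich energy with spontaneous curvature $c_0\in\R$ and its Willmore energy are
\[
\H_{c_0}(f)=\frac14\int_\Sigma(H-c_0)^2\dd\mu,\qquad \W(f)=\H_0(f).
\]
Kuwert and Sch\"atzle \cite{KS04} proved that the Willmore flow of a sphere with $\W\le8\pi$ converges, and Blatt \cite{Bl} showed that convergence can fail at any higher level. The number $8\pi$ is the energy of two round spheres. Our aim is to find its counterpart for the flow of $\H_{c_0}$ at fixed area and enclosed volume.

\subsection{The stationary model and its two-sphere limit shapes}
The Canham--Helfrich model describes a cell membrane as a critical point of $\H_{c_0}$ with prescribed area $\A=A_0>0$ and volume $\V=V_0>0$. We always assume
\[
\sigma:=36\pi V_0^2/A_0^3\in(0,1),\qquad\text{and put}\quad v:=\sqrt\sigma,\quad R:=\sqrt{A_0/4\pi}.
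\]
Two round spheres joined by a closed neck are well-known limit shapes of the model \cite{SBL,FMRWZ}. Give them signed radii $a_1\ge a_2$, where a negative radius means reversed orientation, as for an inward bud. Their total area and volume are $A_0$ and $V_0$ exactly if
\[
a_{1,2}=\frac R2\Big(m\pm\sqrt{2-m^2}\Big),\qquad |m|\le\sqrt2,\qquad P(m):=\frac{3m-m^3}2=v.
\]
The solutions are $m_-=2\sin(\frac13\arcsin v)$ and, if $\sigma\ge\frac12$, also $m_+=2\sin(\frac\pi3-\frac13\arcsin v)$. The least energy $\sum_i\pi(2-c_0a_i)^2$ of such a pair is therefore
\begin{equation}\label{eq:Theta}
\Theta:=8\pi-4\pi m\,c_0R+\pi c_0^2R^2,\qquad
m:=\begin{cases}m_+&\text{if $c_0\ge0$ and $\sigma\ge\frac12$,}\\ m_-&\text{otherwise.}\end{cases}
\end{equation}
From now on, $a_1,a_2$ are the radii belonging to this $m$.

\subsection{Dynamic approach and main results}
With $u=H-c_0$, the \emph{Helfrich flow} is the evolution
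\begin{equation}\label{eq:flow}
\partial_tf=\xi\nu,\qquad \xi=-\big(\Delta u+|A|^2u-\tfrac12Hu^2\big)+\lambda_1H+\lambda_2,
\end{equation}
where $\lambda_1,\lambda_2$ are chosen so that $\A$ and $\V$ stay constant. We say that the flow \emph{converges} if it exists for all times and, after positive reparametrization, tends smoothly to a solution of $\xi=0$. Rupp, Scharrer, and Schlierf \cite[Theorem 1.1]{RSS} proved convergence for embedded spheres $f_0$ satisfying both
\begin{equation}\label{eq:old}
\H_{c_0}(f_0)\le\Omega\qquad\text{and}\qquad\sqrt{\H_{c_0}(f_0)}\le\sqrt{4\pi/\sigma}-\tfrac12c_0\sqrt{A_0}.
\end{equation}
Here, with the constant $C_D$ of the diameter bound \cite[Theorem 1.2]{Sch},
\[
\Omega:=\begin{cases}4\pi+\sqrt{16\pi^2+|c_0|V_0/(2C_D^2A_0)}&\text{if }c_0<0,\\
\max\big\{(\sqrt{8\pi}-\frac12c_0\sqrt{A_0})_+^2,\ 8\pi-6c_0(4\pi^2V_0)^{1/3}\big\}&\text{if }c_0\ge0.\end{cases}
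\]
They left open whether \eqref{eq:old} is sharp.

We call the data $(A_0,V_0,c_0)$ \emph{admissible} if one of the following holds.
\begin{enumerate}[(A)]
\item $|c_0|R\le c_*(\sigma)$. Here $c_*(\sigma)>0$ is fixed in the proofs, and for $\sigma\ge\frac12$ it is a universal multiple of $(1-\sigma)^{-1/2}$.
\item $\sigma\ge\frac12$, $\ 0\le c_0a_1<2$, and $(\sqrt3-m)c_0R\le1$.
\end{enumerate}
Thus every value of $c_0R$, of either sign, is admissible when $\sigma$ is close to $1$. The explicit range (B) contains all data with $\sigma\ge\frac12$ and $0\le c_0R\le\frac12(1+\sqrt3)$.

\begin{theorem}\label{thm:main}
Let $f_0\colon\S^2\to\R^3$ be an immersion with $\A(f_0)=A_0$ and $\V(f_0)=V_0$, and let $c_0\in\R$.
\begin{enumerate}[\upshape(i)]
\item If $f_0$ is embedded and $\H_{c_0}(f_0)\le\Omega$, then the Helfrich flow starting at $f_0$ converges. The flow and its limit are embedded.
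\item If the data are admissible and $\H_{c_0}(f_0)\le\Theta$, then the Helfrich flow starting at $f_0$ converges.
\end{enumerate}
\end{theorem}

Part (i) removes the second condition in \eqref{eq:old} for all parameters. Part (ii) also raises the first threshold: we have $\Theta>\Omega$ unless $c_0=0$, or $\sigma=\frac12$ and $c_0>0$, see Remark \ref{rem:compare}. As $\sigma\to1$ with $c_0R$ fixed, \eqref{eq:old} allows at most $o(1)$ more energy than the round sphere has, whereas $\Theta$ allows $4\pi-o(1)$ more. The new threshold is optimal, even for global existence alone.

\begin{theorem}\label{thm:sharp}
Let the data be admissible, with $\sigma\ne\frac12$ or $c_0\le0$. For every $\delta>0$ there is an axisymmetric immersion $f_0\colon\S^2\to\R^3$ with $\A(f_0)=A_0$, $\V(f_0)=V_0$, and $\H_{c_0}(f_0)<\Theta+\delta$ whose Helfrich flow develops unbounded curvature in finite time.
\end{theorem}

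The same proof works without the constraints.

\begin{theorem}\label{thm:willmore}
For every $\delta>0$ there is an axisymmetric immersion $f_0\colon\S^2\to\R^3$ with $\W(f_0)<8\pi+\delta$ whose Willmore flow develops unbounded curvature in finite time.
\end{theorem}

For higher genus, let $\beta_p$ be the infimum of $\W$ over closed immersed surfaces of genus $p$. Let $\eta_p$ be the infimum of $\H_{c_0}$ over those with area $A_0$ and volume $V_0$.

\begin{theorem}\label{thm:genus}
Let $c_0\in\R$ and let $f_0$ be an embedding of genus $g\ge1$ with area $A_0$, volume $V_0$, and $\H_{c_0}(f_0)\le\Omega$. Suppose that $f_0$ is an axisymmetric torus, or that
\begin{equation}\label{eq:genus}
\H_{c_0}(f_0)\le\min_{1\le p\le g}\big(\eta_{g-p}+\beta_p-4\pi\big).
\end{equation}
Then the Helfrich flow starting at $f_0$ converges. The flow and its limit are embedded.
\end{theorem}

\begin{corollary}\label{cor:genus}
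For all $g$ and $\sigma$, there are embeddings satisfying $\H_{c_0}\le\Omega$ and \eqref{eq:genus} if $|c_0|R$ is small. Moreover, there is $\sigma_0>0$ such that for $c_0=0$ and $\sigma\le\sigma_0$ the flow converges for every embedded surface with $\W\le8\pi$, whatever its genus.
\end{corollary}

We do not compute $c_*(\sigma)$, and we do not determine the optimal threshold outside the range of Theorem \ref{thm:sharp}. Our singular examples have self-intersections, so embedded initial data might allow a higher threshold. Embeddedness is not asserted in Theorem \ref{thm:main}(ii).

\subsection{Relation to previous works}
To our knowledge, \eqref{eq:old} is the best convergence criterion for \eqref{eq:flow} available so far. Its second condition goes back to Rupp's work on the isoperimetric Willmore flow \cite{Ru}. We use the localized energy estimates and the {\L}ojasiewicz argument of \cite{RSS}. For stationary problems, Lagrange multipliers were bounded through test variations by Kuwert--Li \cite{KL} and Scharrer--West \cite{SW}. Blow-ups of the Willmore flow of spheres above $8\pi$ were classified by Lamm--Nguyen \cite{LN}, and M\"ader-Baumdicker--Seidel \cite{MBS} cut them into two spheres. For $c_0=0$, the bound \eqref{eq:genus} appears in the minimization theory of Keller--Mondino--Rivi\`ere \cite{KMR}.

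Our singular examples have the topological type of those of Mayer--Simonett \cite{MaSi} and Blatt \cite{Bl}, up to an inversion. The former observed a finite time singularity of the Willmore flow numerically. The latter proved that a singularity forms in finite or infinite time. We know of no earlier proof of Theorem \ref{thm:willmore}. For surface diffusion, finite time pinching was recently obtained by Wheeler \cite{Whe}.

\subsection{New challenges and strategy of the proofs}
In \cite{RSS}, the second condition in \eqref{eq:old} makes a particular linear system for $\lambda_1,\lambda_2$ invertible. In Section \ref{sec:lagr} we test the equation with all smooth ambient vector fields instead. This fails only near varifolds of constant mean curvature. Section \ref{sec:blow} shows that a flow which avoids these either converges or forms a bubble, which we remove by surgery. For spheres, the surgery leaves two components. In Section \ref{sec:two} we prove that their energy is at least $\Theta$, and the convergence results follow in Section \ref{sec:conv}.

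Section \ref{sec:sing} treats singularities. A thin neck in equilibrium must satisfy the kissing condition $c_0=1/a_1+1/a_2$ of \cite{SBL,FMRWZ}. When this condition fails, we show that the force transmitted through the neck has a sign. The moment of inertia is then almost monotone along the flow. We add a small multiple of it to the energy and start at an almost minimizer of the sum. The sum decreases at a definite rate, which is possible only for a finite time.

\section{Geometric preliminaries}

\subsection{Basic definitions}
We use the conventions of \cite{RSS}. Thus $\Sigma$ is closed, connected, and oriented, and $\V=-\frac13\int\langle f,\nu\rangle\dd\mu$. The unit sphere with inner normal $\nu$ has $H=2$ and positive volume. We write $\H=\H_{c_0}$, $\M=\int H\dd\mu$, and $\|\cdot\|$ for the norm of $L^2(\mu)$. Then
\begin{equation}\label{eq:basic}
\H=\W-\frac{c_0}2\M+\frac{c_0^2}4\A,\qquad \big|\sqrt\H-\sqrt\W\big|\le\frac{|c_0|}2\sqrt\A .
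\end{equation}
In genus $g$ we have $\|A\|^2=4\W-8\pi(1-g)$, and the diameter is at most $C\sqrt{\A\W}$ by \cite{Si}. The winding number $\omega\in BV(\R^3;\mathbb Z)$ of $f$ satisfies
\[
D\omega=f_\#(\nu\mu),\qquad \V=\int\omega\dd x,\qquad \|\omega\|_{L^{3/2}}\le(36\pi)^{-1/3}\A .
\]
In particular $36\pi\V^2\le\A^3$. By scaling, \emph{we assume $R=1$ from now on}.

\subsection{The area and volume preserving Helfrich flow}
The multipliers in \eqref{eq:flow} are determined by $\int\xi\dd\mu=\int\xi H\dd\mu=0$ if $H$ is not constant. Since $\sigma<1$, this is the case for immersed spheres and for embeddings, by the theorems of Hopf and Aleksandrov. There is then a unique maximal solution on an interval $[0,T)$ by \cite{NY}, and $\frac{\mathrm d}{\mathrm dt}\H=-\frac12\|\xi\|^2$. Put
\[
\kappa(t,\rho)=\sup_{x\in\R^3}\int_{f(t)^{-1}(B_\rho(x))}|A|^2\dd\mu,\qquad \mathcal L=\lambda_1^2+|\lambda_2|^{4/3}+c_0^4 .
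\]
We quote four facts from \cite{RSS}. The first three hold for every Helfrich flow, with universal $\eps_0,C>0$.
\begin{enumerate}[(F1)]
\item \cite[Corollary 3.4]{RSS} If $\kappa(\cdot,\rho)<\eps_0$ on $[s,t]$, then
\[\kappa(t,\rho/2)\le\kappa(s,\rho)+C\int_s^t(\rho^{-4}+\mathcal L)\,\kappa(\cdot,\rho).\]
\item \cite[Proposition 5.2]{RSS} If $\kappa(\cdot,\rho)\le\eps_0/2$ on $[s,t]$, $t-s\le\rho^4$, and $\int_s^t\mathcal L\le\bar L$, then $|\nabla^kA|\le C(k,\bar L)(t-s)^{-(k+1)/4}$ at time $t$, for all $k\ge0$.
\item \cite[Lemma 6.2]{RSS} Suppose that $f(t_j)$, with $t_j\to T$, tends smoothly after translation and positive reparametrization to a solution of $\xi=0$ on $\Sigma$ with nonconstant $H$. Then the flow converges.
\item A flow starting at an embedding with $\H<\Omega$ stays embedded \cite[Proposition 2.9]{RSS}. Every varifold limit of translates of its time slices has density less than $2$ at all points; see the proof of \cite[Proposition 8.2]{RSS}, which rests on \cite{RS,Sch}. Every smooth local limit $\hat f$ of $(f(t_j)-x_j)/r_j$, with $r_j\to0$, satisfies $4\pi\theta_\infty+\W(\hat f)<8\pi$, where $\theta_\infty$ is its density at infinity \cite[Lemma 7.3]{RSS}.
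\end{enumerate}
For arbitrary immersions, the monotonicity formula gives, as in \cite[(A.23)]{KS04},
\begin{equation}\label{eq:dens}
4\pi\theta_\infty+\W(\hat f)\le\liminf_{j\to\infty}\W(f(t_j)).
\end{equation}

\section{A priori control of the Lagrange multipliers}\label{sec:lagr}

We measure the independence of the two constraints by
\[
\D(f):=\min_{a^2+b^2=1}\ \sup\Big\{\int_\Sigma(aH+b)\langle\nu,X\circ f\rangle\dd\mu\ :\ \|X\|_{C^2(\R^3;\R^3)}\le1\Big\}.
\]
Clearly $\D(f)\le\int|H-h|\dd\mu$ for every $h\in\R$.

\begin{lemma}\label{lem:lagr}
We have $\D(f)\,(|\lambda_1|+|\lambda_2|)\le C(1+\|\xi\|)$, where $C$ depends only on $c_0$ and on upper bounds for $\A(f)$ and $\|A\|$.
\end{lemma}
\begin{proof}
In an orthonormal frame $e_1,e_2$, the variation $f+sX\circ f$ changes $\mathrm d\mu$ at the rate $\div_\Sigma X\dd\mu$ and $H$ at the rate
\[
\langle\nu,D^2X(e_i,e_i)\rangle+H\langle\nu,DX\,\nu\rangle-2A_{ij}\langle e_i,DX\,e_j\rangle .
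\]
Hence $|\H'(f)(X\circ f)|\le C\|X\|_{C^2}$. The claim follows because, by \eqref{eq:flow},
\[
\int(\lambda_1H+\lambda_2)\langle\nu,X\rangle\dd\mu=\int\xi\langle\nu,X\rangle\dd\mu+2\H'(f)(X\circ f).\qedhere
\]
\end{proof}

\begin{remark}\label{rem:deform}
Fix $X_1,\dots,X_n\in C_c^\infty(\R^3;\R^3)$. The second fundamental form of $f+\sum s_iX_i\circ f$ is an affine function of $A$ with coefficients smooth in $(s,f,\nu)$. Its area, volume, and energies are therefore bounded in $C^2$ as functions of $s$ near $0$. The bounds and the neighborhood are uniform among immersions into a fixed ball with bounded $\A$ and $\|A\|$.
\end{remark}

\begin{proposition}\label{prop:deg}
Let $f_j\colon\Sigma\to\R^3$ be immersions with area $A_0$, volume $V_0$, bounded Willmore energy, and $\D(f_j)\to0$. After translations and passing to a subsequence, the following holds.
\begin{enumerate}[\upshape(i)]
\item The $f_j$ converge to a varifold having a point of density at least $2$.
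\item If $\sigma\ge\frac12$ or $\limsup\W(f_j)\le8\pi$, then $\sigma=\frac12$ and $\liminf\H(f_j)\ge\Theta$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that the $f_j$ lie in a fixed ball and converge to an integral varifold $V$ \cite{Al}, and that their winding numbers converge in $L^1$ to some $\omega$. Let $\mu,\theta,\vec H$ be the weight, density, and mean curvature of $V$. Then $\mu(\R^3)=A_0$, $\int\omega=V_0$, and $D\omega=\vec n\mu$ with $|\vec n|\le1$. By the monotonicity formula, the images converge in Hausdorff distance to $\operatorname{spt}\mu$, which is thus connected.

White \cite[Theorems 1.1 and 1.2]{Wh09} proved that if integral varifolds without boundary mod $2$ converge with locally bounded first variation, then the associated chains mod $2$ converge to that of the limit. Hence $\theta|\vec n|$ is an integer of the same parity as $\theta$ almost everywhere, and neither $V$ nor its tangent cones have boundary mod $2$.

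Since $\D(f_j)\to0$, we have $a\vec H+b\vec n=0$ for some $(a,b)\ne0$. Testing with $X(x)=x$ gives $2aA_0+3bV_0=0$. Consequently
\begin{equation}\label{eq:cmc}
\vec H=h\vec n\quad\text{with }h=\frac{2A_0}{3V_0},\qquad \W(V)=\frac{4\pi}{\sigma A_0}\int|\vec n|^2\dd\mu\le\frac{4\pi}\sigma .
\end{equation}

(i) Suppose $\theta<2$ everywhere. The link of a tangent cone is a stationary geodesic net \cite{AA} of multiplicity one. At each vertex an even number of arcs meet, and fewer than four. So the link is a single great circle. By Allard's theorem \cite{Al}, $V$ is a closed connected embedded $C^{1,\alpha}$ surface with $\theta=|\vec n|=1$, and $\omega$ is the indicator function of its interior. By \eqref{eq:cmc} the surface is smooth with constant mean curvature. Aleksandrov's theorem gives $\sigma=1$, a contradiction.

(ii) Either assumption gives $\W(V)\le8\pi$. For every $p\in\R^3$, the monotonicity identity \cite[Appendix A]{KS04} reads
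\[
\W(V)=4\pi\theta(p)+\frac14\int\Big|\vec H(x)+4\frac{(x-p)^\perp}{|x-p|^2}\Big|^2\dd\mu(x).
\]
By (i), we get $\W(V)=8\pi$ and $\theta\le2$, so $|\vec n|\in\{0,1\}$ almost everywhere. Let $Z=\{\theta=2\}$. Using a countable dense subset of $Z$, we see that for almost every $x$,
\[
|x-p|^2\vec H(x)+4(x-p)^\perp=0\qquad\text{for all }p\in Z.
\]
As $V_0>0$, there is such an $x$ with $\vec H(x)\ne0$, so $Z$ lies in a sphere. If $\{\vec n=0\}$ had positive measure, $Z$ would also lie in a plane and hence be a null set. But $Z$ contains almost all of $\{\vec n=0\}$ by parity. Therefore $|\vec n|=1$ almost everywhere, and \eqref{eq:cmc} gives $\sigma=\frac12$.

For continuous $X$ we now have $\int|\nu_j-X|^2\dd\mu_j\to\int|\vec n-X|^2\dd\mu$, and the limit can be made arbitrarily small. It follows that $\M(f_j)\to\int\langle\vec H,\vec n\rangle\dd\mu=8\sqrt2\pi$. By \eqref{eq:basic}, $\liminf\H(f_j)$ is at least the energy of two equal spheres, which is at least $\Theta$.
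\end{proof}

\section{Construction of a blow-up}\label{sec:blow}

\subsection{Convergence or concentration}
The next result follows the scheme of \cite{KS01,KS02,RSS}. By Proposition \ref{prop:deg}, its hypothesis holds at every energy if $\sigma>\frac12$.

\begin{proposition}\label{prop:dich}
Let $f$ be a maximal Helfrich flow with $\inf_t\D(f(t))>0$. Either the flow converges, or there are $t_j\to T$, $r_j\to0$, and $x_j\in\R^3$ such that $(f(t_j)-x_j)/r_j$ converges locally smoothly to a proper Willmore immersion with $A\not\equiv0$.
\end{proposition}
\begin{proof}
Lemma \ref{lem:lagr} gives $\int_s^t\mathcal L\le C\big(t-s+\H(f(s))-\H(f(t))\big)$. Let $\Gamma$ balls of radius $\frac12$ cover the unit ball. If $\kappa(\cdot,\rho)<\eps_0$ on $[s,t]$, then (F1) and Gronwall's inequality give
\begin{equation}\label{eq:gron}
\kappa(t,\rho)\le\Gamma\kappa(s,\rho)\exp\Big(C\int_s^t(\rho^{-4}+\mathcal L)\Big).
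\end{equation}
Choose $s_0<T$ and $c\in(0,1)$ so that the exponential is at most $2$ whenever $\rho\le1$ and $s_0\le s\le t\le s+c\rho^4$. Put $\eps=\eps_0/(4\Gamma^2)$.

Suppose $s\ge s_0$, $\rho\le1$, and $\kappa(s,\rho)\le\eps$. A continuity argument shows $\kappa(\cdot,\rho)\le2\Gamma\eps$ on $[s,s+c\rho^4]\cap[0,T)$, so (F2) applies there. If $T\le s+c\rho^4$, then all $\nabla^kA$ are bounded up to $T$. So are the multipliers, since $\min_h\|H-h\|$ is bounded below. As in \cite[pp.~330--332]{KS02}, the flow then extends beyond $T$. Hence $s+c\rho^4<T$.

Inductively, let $r_j$ be the largest $\rho\le1$ with $\kappa(s_j,\rho)\le\eps$, and put $s_{j+1}=s_j+cr_j^4$. Then $s_j\to T$, because $r_j$ is bounded below on compact time intervals. By the energy identity and (F2), there are $t_j$ in the second half of $[s_j,s_{j+1}]$ at which
\begin{equation}\label{eq:good}
r_j^2\|\xi\|\to0,\qquad|\nabla^kA|\le C_kr_j^{-k-1}.
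\end{equation}

Suppose $r_j$ is bounded below along a subsequence. By the compactness theorem \cite[Theorem 4.2]{KS01} and the diameter bound, translates of $f(t_j)$ subconverge smoothly to an immersion of $\Sigma$ with $\D>0$ and $\xi=0$. The flow converges by (F3).

Otherwise $r_j\to0$, and we keep only those $j$ with $r_{j+1}<r_j$. Then $\kappa(s_{j+1},r_j)>\eps$, so $\kappa(t_j,r_j)>\eps/(2\Gamma)$ by \eqref{eq:gron}. For suitable $x_j$, the same compactness theorem gives a limit with $A\not\equiv0$. By \eqref{eq:flow}, Lemma \ref{lem:lagr}, and \eqref{eq:good}, the $L^2$ norm of $\Delta H+|A^0|^2H$ on the rescaled surfaces is at most $Cr_j^2(1+\|\xi\|+r_j^{-1})\to0$. So the limit is Willmore.
\end{proof}

\subsection{Removing the bubble}
In the second alternative, let $\hat f\colon\hat\Sigma\to\R^3$ be a connected component of the limit with $A\not\equiv0$. We call it a \emph{bubble}. It is complete with $\|A\|<\infty$, and it is noncompact because the rescaled areas diverge. Its genus $p$ is at most the genus $g$ of $\Sigma$.

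\begin{lemma}\label{lem:surgery}
If the bubble has $\theta_\infty<3$, then one of the following holds.
\begin{enumerate}[\upshape(a)]
\item It has one end, and there is a closed nonround Willmore surface of genus $p$ and energy $\W(\hat f)+4\pi$.
\item It has two ends.
\end{enumerate}
In both cases there are closed oriented immersed surfaces $f_j'$ with
\[
\A(f_j')\to A_0,\qquad\V(f_j')\to V_0,\qquad\H(f_j')=\H(f(t_j))-\W(\hat f)+o(1),
\]
which differ from $f(t_j)$ only in pieces of area $o(1)$. In case {\upshape(a)}, $f_j'$ is connected of genus $g-p$. In case {\upshape(b)} with $g=0$, it consists of two spheres.
\end{lemma}
\begin{proof}
By \cite{Wh87,MuSv}, $\hat\Sigma$ is a closed surface with finitely many punctures. The ends have multiplicities $n_i\ge1$ with $\sum n_i=\theta_\infty$, and $\int K\dd\mu=2\pi(\chi(\hat\Sigma)-\sum n_i)\in4\pi\mathbb Z$. Thus $\sum(n_i+1)$ is even, which leaves one or two ends of multiplicity one.

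By \cite[Lemma 4.3]{KS04}, the inversion of a noncompact Willmore surface with $\|A\|<\infty$ and $\theta_\infty<2$ closes up to a smooth Willmore surface with $4\pi$ more energy. If this surface were round, $\hat f$ would be a plane. This gives (a).

The interior estimate \cite[Theorem 2.10]{KS01} shows $|\hat f||A|\to0$ at infinity. So each blow-down of an end is a union of planes, and by the area growth it is a single plane through $0$. For large $\varrho$, each end therefore crosses the scale $\varrho$ as the graph of a function $y$ over a planar annulus with radii $\varrho$ and $3\varrho$, where
\[
\varrho^{-1}|y|+|Dy|+\varrho|D^2y|\to0\qquad\text{as }\varrho\to\infty.
\]
If $\varrho=\varrho_j\to\infty$ slowly enough, the rescaled surfaces contain such graphs too, and $\varrho_jr_j\to0$. Moreover, these graphs bound a piece which is diffeomorphic to $\hat\Sigma$ and has Willmore energy $\W(\hat f)+o(1)$. Delete this piece, cut each $y$ off to zero near the inner circle, and insert flat disks. The new pieces have Willmore energy $o(1)$. After scaling back, all changed pieces have area $O(\varrho_j^2r_j^2)$. Hence $\A$, $\V$, and $\M$ change by $o(1)$.
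\end{proof}

\section{The energy of two components}\label{sec:two}

In this section $C$ is universal, while $C'$ may depend on the data. We put $\vartheta=\sqrt{1-\sigma}$.

\subsection{Total mean curvature and isoperimetric deficit}

\begin{lemma}\label{lem:M}
A closed oriented immersed surface, possibly disconnected, with area $4\pi$ and volume $\frac{4\pi}3(1-\delta)>0$ satisfies $|\M-8\pi|\le C\sqrt\delta\,\|H-2\|+C\delta$.
\end{lemma}
\begin{proof}
Let $E=\{\omega\ge1\}$ and $\tilde\omega=\omega-1_E$. From $\V\le|E|^{1/3}\|\omega\|_{L^{3/2}}$ we get $\frac{4\pi}3(1-\delta)^3\le|E|\le\frac{4\pi}3$. So the ball $B_E$ of volume $|E|$ has perimeter at least $4\pi(1-\delta)^2$. The coarea formula gives $\operatorname{Per}(E)+|D\tilde\omega|(\R^3)\le4\pi$, whence $|D\tilde\omega|(\R^3)\le C\delta$. The inequalities of Sobolev and Hardy yield $\int|\tilde\omega|(1+|x|^{-1})\dd x\le C\delta$.

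The Fusco--Julin inequality \cite{FJ} states that, after a translation,
\[
\operatorname{Per}(E)-\int_E\frac2{|x|}\dd x\le C\big(\operatorname{Per}(E)-\operatorname{Per}(B_E)\big).
\]
Thus $\int_E|x|^{-1}\ge2\pi-C\delta$. For the unit ball $B$ we have $\int_B|x|^{-1}=2\pi$, and so
\[
\int_{E\triangle B}\big||x|^{-1}-1\big|=\int_B(|x|^{-1}-1)-\int_E(|x|^{-1}-1)\le C\delta.
\]
With $s=-\langle\nu,x/|x|\rangle$ we conclude
\begin{equation}\label{eq:FJ}
\int|\omega-1_B|\,\big||x|^{-1}-1\big|\dd x\le C\delta,\qquad\int(1-s)\dd\mu=4\pi-\int\frac{2\omega}{|x|}\dd x\le C\delta .
\end{equation}
Let $\phi=\min\{1,(|x|-1)^2\}$. The function $\div(\phi x/|x|)$ has integral zero over $B$ and is bounded by $C||x|^{-1}-1|$. By the divergence theorem and \eqref{eq:FJ}, $\int\phi s\dd\mu\le C\delta$, and hence $\int\phi\dd\mu\le C\delta$.

Fix $X\in C_c^\infty$ with $X(x)=x$ for $|x|\le2$, and put $q=-\langle X,\nu\rangle$. The preceding estimates give $\|q-1\|^2\le C\delta$ and
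\[
\int Hq\dd\mu=\int\div_\Sigma X\dd\mu=8\pi+O(\delta),\qquad\int q\dd\mu=\int\omega\div X\dd x=4\pi+O(\delta).
\]
Now write $\M-8\pi=\int(H-2)(1-q)\dd\mu+\int(H-2)q\dd\mu$.
\end{proof}

Since $(m-1)^2(m+2)=2(1-v)$, the number $|m-1|$ is comparable to $\vartheta$. For surfaces as in Lemma \ref{lem:M} with $\delta\le2(1-v)$, it follows from \eqref{eq:basic} and $\W\ge4\pi$ that
\begin{equation}\label{eq:HW}
\big|(\H-\Theta)-(\W-8\pi)\big|\le C|c_0|\vartheta\sqrt\W .
\end{equation}
In range (A), the choice of $c_*$ makes $|c_0|\vartheta$ as small as we wish.

Next consider an immersed sphere for which $w=\W-4\pi$ is small. Define its \emph{signed radius} $\rho$ and its deficit $\delta\in[0,1)$ by $\A=4\pi\rho^2$ and $\V=\frac{4\pi}3\rho^3(1-\delta)$. Then
\begin{equation}\label{eq:DLM}
\|A-\rho^{-1}\mathrm{Id}\|^2\le Cw,\qquad\delta\le Cw,\qquad|\M-8\pi\rho|\le C|\rho|\sqrt{w\delta}.
\end{equation}
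The first estimate is due to De Lellis--M\"uller \cite{DM} and the second to R\"oger--Sch\"atzle \cite{RoSc}. The third follows from these and Lemma \ref{lem:M}.

\subsection{A stable two-sphere inequality}

\begin{proposition}\label{prop:two}
For admissible data there are $c,\delta_0>0$ with the following property. Let $h_1,h_2$ be immersed spheres, and put
\[
w=\sum_i\W(h_i)-8\pi,\qquad\mathcal E=\Big|\sum_i\A(h_i)-A_0\Big|+\Big|\sum_i\V(h_i)-V_0\Big|.
\]
If $\mathcal E\le\delta_0$ and $\sum_i\H(h_i)\le\Theta+\delta_0$, then $\sum_i\H(h_i)\ge\Theta+cw-C'\mathcal E$.
\end{proposition}
\begin{proof}
The claim is trivial for $c_0=0$, so let $c_0\ne0$. Rescaling by a factor $1+O(\mathcal E)$ changes the energy by at most $C'\mathcal E$. We may thus assume that the total area is $4\pi$ and the total volume is $\frac{4\pi}3v'$ with $|v'-v|\le C\mathcal E$. Let $w_i=\W(h_i)-4\pi\ge0$ and $\A(h_i)=4\pi\rho_i^2$, with $|\rho_1|\ge|\rho_2|$. For any choice of the signs of $\rho_i$, the sum $n=\rho_1+\rho_2$ satisfies $P(n)=\rho_1^3+\rho_2^3$ and
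\begin{equation}\label{eq:sum}
\sum_i\H(h_i)-\Theta=w+4\pi c_0(m-n)-\frac{c_0}2\sum_i\big(\M(h_i)-8\pi\rho_i\big).
\end{equation}

\textbf{Range (B).} Take $\rho_i>0$, so that $n\in[1,\sqrt2]$. The isoperimetric inequality gives $P(n)\ge v'$. Since $P$ decreases on this interval and $P'(m)\ne0$, we get $n\le m+C'\mathcal E$. By Cauchy--Schwarz, $\M(h_i)\le\rho_i(8\pi+w_i)$. Fix $\bar a\in(a_1,1)$ with $c_0\bar a<2$. If $\rho_1\le\bar a$, then \eqref{eq:sum} gives the claim with $c=1-c_0\bar a/2$.

Suppose $\rho_1>\bar a$. By \eqref{eq:basic}, $\H(h_i)\ge F(\rho_i^2)$ for the convex function $F(t)=\pi(2-c_0\sqrt t)_+^2$. Therefore
\[
\sum_i\H(h_i)\ge F(\bar a^2)+F(1-\bar a^2)=\Theta+4\pi c_0\big(m-\bar a-\sqrt{1-\bar a^2}\big).
\]
The last term is positive, so this case does not occur for small $\delta_0$.

\textbf{Range (A).} By \eqref{eq:HW}, $w$ is small. We take for $\rho_i$ the signed radii, with deficits $\delta_i$. Then \eqref{eq:DLM} applies and
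\begin{equation}\label{eq:P}
P(n)-P(m)=v'-v+\rho_1^3\delta_1+\rho_2^3\delta_2 .
\end{equation}
The roots of $P-v$ are simple. Hence $n$ is within $C(\sigma)(w+\mathcal E)$ of a root $m'\in[-\sqrt2,\sqrt2]$, and $c_0(m-m')\ge0$ by the choice of $m$. So the right side of \eqref{eq:sum} is at least $(1-C(\sigma)|c_0|)w-C'\mathcal E$. This proves the claim if $c_*(\sigma)$ is small. The constant $C(\sigma)$ is bounded on $[\frac12,\sigma_1]$ for every $\sigma_1<1$.

It remains to obtain the stated form of $c_*$ for $\sigma$ close to $1$. As $v'\le|\rho_1|^3+|\rho_2|^3\le|\rho_1|$, we then have $|\rho_2|\le C\vartheta$, $\rho_1^3\ge\frac12$, and $n>0$. Concavity of $P$ on $[0,\infty)$ and \eqref{eq:P} give
\[
P'(m)(n-m)\ge\tfrac12\delta_1-C\vartheta^3w-C\mathcal E .
\]
The number $P'(m)=\frac32(1-m^2)$ has the sign of $-c_0$, and its modulus is comparable to $\vartheta$. Inserting this and \eqref{eq:DLM} into \eqref{eq:sum}, and using Young's inequality, we find
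\[
\sum_i\H(h_i)-\Theta\ge w+|c_0|\Big(\frac{\delta_1}{C\vartheta}-C\sqrt{w\delta_1}-C\vartheta w\Big)-C'\mathcal E\ge(1-C|c_0|\vartheta)w-C'\mathcal E.\qedhere
\]
\end{proof}

By approximation, \eqref{eq:DLM} and Proposition \ref{prop:two} also hold for $C^{1,1}$ immersions.

\begin{remark}\label{rem:compare}
For $c_0>0$ we have $\Theta-\pi(2\sqrt2-c_0)^2=4\pi c_0(\sqrt2-m)$ and $4\pi m\le8\pi v<6(4\pi^2V_0)^{1/3}$. For $c_0<0$, testing the diameter bound on a round sphere gives $C_D\ge1/(4\pi)$. So $\Omega-8\pi\le\frac\pi3v|c_0|$, while $\Theta-8\pi\ge\frac{8\pi}3v|c_0|$. This proves the comparison of $\Theta$ and $\Omega$ stated in the introduction.

The least Willmore energy of embedded spheres with ratio $\sigma$ is less than $8\pi$ and decreases in $\sigma$ \cite{Schy}. By \eqref{eq:HW}, after decreasing $c_*$, there are embedded initial data with $\H<\Theta$ throughout range (A).
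\end{remark}

\section{Convergence below the thresholds}\label{sec:conv}

If $\xi=0$ initially, the flow is stationary. Otherwise the energy drops at once, and embeddedness persists for a short time. We may therefore assume that all energy inequalities are strict.

\begin{proof}[Proof of Theorems \ref{thm:main}{\upshape(i)} and \ref{thm:genus}]
By (F4) and Proposition \ref{prop:deg}(i), $\inf_t\D(f(t))>0$. Suppose that Proposition \ref{prop:dich} produces a bubble. By (F4), we are in case (a) of Lemma \ref{lem:surgery}, and the closed Willmore surface has energy less than $8\pi$. Nonround Willmore spheres have energy at least $16\pi$ by Bryant's classification \cite{Br}. Hence $1\le p\le g$, which is a contradiction if $g=0$.

Assume \eqref{eq:genus}. After translations and along a subsequence, the measures $H\nu\mu$ and $\nu\mu$ of $f(t_j)$ converge weakly. Their limits are linearly independent because $\inf_t\D>0$, and the surfaces $f_j'$ have the same limits. So there are fixed $X_1,X_2\in C_c^\infty$ on which the first variations of $(\A,\V)$ at $f_j'$ tend to an invertible matrix. By Remark \ref{rem:deform} and the inverse function theorem, we can restore both constraints for $f_j'$ at an energy cost $o(1)$. Thus
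\[
\eta_{g-p}\le\H(f_0)-\W(\hat f)\le\H(f_0)-\beta_p+4\pi,
\]
contradicting the strict form of \eqref{eq:genus}.

An axisymmetric torus stays axisymmetric, and the hyperbolic length $\int r^{-1}\dd s$ of its profile stays bounded if $\H<\Omega$ \cite[Lemma 8.1, Proposition 8.2]{RSS}. Here $r$ is the distance to the axis. Hence $\max r\le C\min r$ and $A_0\le C\max r^2$, so $r$ is bounded below. The symmetry then gives $\kappa(t,\rho)\le C\rho$, which excludes bubbles.

In all cases the flow converges, and embeddedness follows from (F4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}{\upshape(ii)}]
In range (A), \eqref{eq:HW} gives $\W\le8\pi+C|c_0|\vartheta$ along the flow. In range (B), the last condition says $\Theta\le\pi(2\sqrt3-c_0)^2$, and $c_0<2\sqrt3$. Using \eqref{eq:basic}, we get $\sup_t\W<12\pi$ in both cases.

Next, $\inf_t\D>0$. For $\sigma\ge\frac12$ this follows from Proposition \ref{prop:deg}(ii). For $\sigma<\frac12$, the same statement and a diagonal argument give $\delta(\sigma)>0$ such that $\D$ is bounded below on spheres with area $A_0$, volume $V_0$, and $\W\le8\pi+\delta(\sigma)$. We decrease $c_*(\sigma)$ accordingly.

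By \eqref{eq:dens}, Lemma \ref{lem:surgery} applies to any bubble. Case (a) gives a nonround Willmore sphere of energy less than $12\pi$, contrary to \cite{Br}. In case (b) we have $\limsup\H(f_j')<\Theta$, contrary to Proposition \ref{prop:two}. So the flow converges by Proposition \ref{prop:dich}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:genus}]
Let $c_0=0$. We have $\beta_p\ge2\pi^2$ for $p\ge1$ by \cite{MN}, and $4\pi^2-4\pi>8\pi$. So the two energy conditions reduce to $\W\le\min\{8\pi,\eta_0+\beta_g-4\pi\}$. The number $\eta_g$ is strictly below this minimum by \cite{KM,MoSc}. Since surfaces with $\W<8\pi$ are embedded, the first claim follows for $c_0=0$, and then for small $c_0$ by \eqref{eq:basic}. The second claim holds because $\eta_0\to8\pi$ as $\sigma\to0$ \cite{Schy}.
\end{proof}

\section{Finite time singularities}\label{sec:sing}

We prove Theorems \ref{thm:sharp} and \ref{thm:willmore} together. The \emph{constrained case} is that of Theorem \ref{thm:sharp}. If $\sigma=\frac12$ and $c_0=0$, we use the radii belonging to $m_-$, which also have energy $\Theta=8\pi$. In the \emph{free case} we put $c_0=\lambda_1=\lambda_2=0$ in \eqref{eq:flow}, and take $a_1,a_2$ from any fixed $\sigma\in(\frac12,1)$.

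In all cases $a_1>|a_2|>0$. We also have $|c_0|<|1/a_1+1/a_2|=2m/|m^2-1|$. This is clear in range (B), and it holds in range (A) after decreasing $c_*$. With $\tau=-\operatorname{sign}a_2$, it follows that
\begin{equation}\label{eq:kiss}
\chi:=\tau\Big(c_0-\frac1{a_1}-\frac1{a_2}\Big)>0 .
\end{equation}
Since $a_1a_2(a_1-a_2)\ne0$, total area and volume are coordinates on pairs of radii near $(a_1,a_2)$. Constants may now depend on the data.

\subsection{Axisymmetric spheres with a thin neck}
An axisymmetric immersed sphere has a profile $\gamma=(r,z)\colon[0,L]\to\R^2$ with $\gamma'=(\cos\psi,\sin\psi)$, $\psi(0)=0$, $r(0)=r(L)=0$, and $r>0$ in between. Its normal is $(-\sin\psi,\cos\psi)$, and
\[
\mathrm d\mu=2\pi r\dd s,\quad H=\psi'+\frac{\sin\psi}r,\quad(r\sin\psi)'=rH\cos\psi,\quad\V=\frac12\int r\sin\psi\dd\mu .
\]
Integrating $(\min\{r,\eta\}\cos\psi)'$ shows $\int_{\{r<\eta\}}\cos^2\psi\dd s\le\eta\int|\psi'\sin\psi|\dd s$. Also $\int_{\{r<\eta\}}\sin^2\psi\dd s\le\eta\int r^{-1}\sin^2\psi\dd s$. Hence
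\begin{equation}\label{eq:length}
|\{s\in[0,L]:r(s)<\eta\}|\le C\eta\|A\|^2 .
\end{equation}

Let $\gamma_*\colon[0,L_*]\to\R^2$ be the semicircle from $(0,-2a_1)$ to $(0,0)$ followed by the semicircle from $(0,0)$ to $(0,2a_2)$. It meets the origin at $s_*=\pi a_1$. Let $\mathcal C$ be the class of smooth axisymmetric immersed spheres with $\psi(L)=(1-2\tau)\pi$. In the constrained case we also require area $A_0$ and volume $V_0$. By uniqueness, the flow preserves equivariance under all rotations and reflections fixing the axis. By continuity, it preserves $\psi(L)$. So it preserves $\mathcal C$.

We translate each profile so that $\gamma(0)=\gamma_*(0)$, extend all profiles as constants to $[0,\infty)$, and put
\[
d(f):=\sup|\gamma-\gamma_*|+|\W(f)-8\pi| .
\]

\begin{lemma}\label{lem:exist}
There is a sequence in $\mathcal C$ with $d\to0$.
\end{lemma}
\begin{proof}
Let $(a_1',a_2')$ be near $(a_1,a_2)$. Let $\zeta$ be a cutoff function of $r/\sqrt\eps$, equal to $1$ for $r\le\sqrt\eps$ and to $0$ for $r\ge2\sqrt\eps$. Join the two semicircles with radii $a_i'$, translated vertically as needed, by two arcs over $\eps\le r\le2\sqrt\eps$ on which
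\[
\sin\psi=\zeta\,\tau\eps/r+(1-\zeta)\,r/a_i' .
\]
We take $\cos\psi\le0$ on the first arc and $\cos\psi\ge0$ on the second. The arcs meet smoothly at the waist of a catenoid, and $\psi(L)=(1-2\tau)\pi$. Since $H$ is bounded, $\W\to8\pi$ as $\eps\to0$. Area and volume converge uniformly in $(a_1',a_2')$ to those of the two spheres. By Brouwer degree, the constraints hold for suitable $a_i'\to a_i$.
\end{proof}

For $f\in\mathcal C$ with small $d(f)$, let $\bar s$ minimize $r$ on $[s_*-|a_2|,s_*+|a_2|]$. Put $\eps=r(\bar s)$, $S_1=\{s<\bar s\}$, and $S_2=\{s>\bar s\}$. Unless stated otherwise, limits below refer to an arbitrary sequence in $\mathcal C$ with $d\to0$, whose index we omit.

\begin{lemma}\label{lem:neck}
We have $\bar s\to s_*$, $\eps\to0$, $L\to L_*$, and the following.
\begin{enumerate}[\upshape(i)]
\item $\gamma\to\gamma_*$ in $C^1$ away from $0,s_*,L_*$, and $\int_{S_i}(H-2/a_i)^2\dd\mu\to0$. In particular $\H\to\Theta$.
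\item Locally uniformly in $t\in\R$,
\[
\eps^{-1}r(\bar s+\eps t)\to\sqrt{1+t^2},\qquad\gamma'(\bar s+\eps t)\to(t,\tau)/\sqrt{1+t^2}.
\]
\item $\sin\psi(s_1)\to0$ whenever $r(s_1)\to0$ and $|s_1-\bar s|/\eps\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first three limits follow from uniform convergence and \eqref{eq:length}. Away from the axis, $\gamma$ is bounded in $W^{2,2}$. Hence it converges there in $C^1$, and $H$ converges weakly. This gives $\mu(S_i)\to4\pi a_i^2$ and $\int_{S_i}H\dd\mu\to8\pi a_i$. Expanding the squares and using $\W\to8\pi$ proves (i).

Suppose that $r(s_1)\to0$ while $\sin\psi(s_1)$ stays away from $0$, and rescale about $s_1$ by $r(s_1)$. By (i), the rescaled $\int H^2r\dd s$ tends to zero on bounded intervals. Continuous dependence for the system $r'=\cos\psi$, $\psi'=H-r^{-1}\sin\psi$ gives $C^1_{\rm loc}$ subconvergence to a complete catenary. Since $\cos\psi(\bar s)=0$, this proves (ii) with $\sin\psi(\bar s)=\pm1$ in place of $\tau$.

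Suppose that (iii) fails at $s_1$. Let $s_2\in\{0,\bar s,L\}$ have the same limit as $s_1$, so that $r(s_2)\le r(s_1)$. A catenary stays away from the axis, so $|s_1-s_2|/r(s_1)\to\infty$. Between $s_1$ and $s_2$, the function $r$ thus attains an interior maximum at some $s_3$, with $2r(s_1)\le r(s_3)\to0$. Rescaling about $s_3$ gives a catenary with its waist at $s_3$. The interval $|s-s_3|\le r(s_3)$ then contains neither $s_1$ nor $s_2$, and $r>r(s_3)$ at its endpoints. This contradiction proves (iii).

By (i) and (iii), the total turning is that of the two semicircles and the catenary, namely $\pi-\tau\pi-\pi\sin\psi(\bar s)$. The definition of $\mathcal C$ forces $\sin\psi(\bar s)=\tau$.
\end{proof}

In particular, for small $d$ we have
\begin{equation}\label{eq:cos}
\pm\cos\psi\ge\tfrac12\ \text{ if }\ \eps\le\pm(s-\bar s)\le\tfrac12|a_2|,\qquad\pm\cos\psi\ge-\tfrac12\ \text{ if }\ 0\le\pm(s-\bar s)\le\eps,
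\end{equation}
and $r$ is comparable to $\eps+|s-\bar s|$ on these intervals. The two limit spheres meet in one point and have different mean curvatures. So (i) also shows that $\D$ is bounded below for small $d$.

\subsection{An energy barrier}

\begin{proposition}\label{prop:barrier}
There is $d_1>0$ such that $\H>\Theta$ on $\{f\in\mathcal C:d(f)\le d_1\}$. If $\H\to\Theta$ along a sequence in this set, then $\W\to8\pi$, and the profiles subconverge uniformly to two consecutive semicircles with signed radii in the coordinate neighborhood of $(a_1,a_2)$.
\end{proposition}
\begin{proof}
First let $d\to0$, and put $b=\eps^{1/3}$. Let $N_i\subset S_i$ be the arc from $\bar s$ to the nearest point with $r=b$, and define $k_i$ by $\sin\psi=k_ib$ at that point. Then $k_ib\to0$ by Lemma \ref{lem:neck}(iii). Replace $N_i$ by the spherical cap $D_i$ with $\sin\psi=k_ir$ for $0\le r\le b$. This closes $S_i$ to a $C^{1,1}$ sphere $h_i$, whose signed radius $\rho_i$ tends to $a_i$. Put
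\[
w=\sum_i\W(h_i)-8\pi,\qquad Q=\frac14\sum_i\int_{N_i}(H-2k_i)^2\dd\mu,\qquad\Lambda=\eps+w+Q .
\]
Then $\Lambda\to0$. Restricting the first estimate in \eqref{eq:DLM} to $D_i$ gives $b^2(k_i-1/\rho_i)^2\le Cw$. With $Y=b^2(b^2+w+Q)$, we infer
\begin{equation}\label{eq:errors}
(1+k_i^2)Y\le C(b^2+w+Q)^2=o(\Lambda),\qquad\eps|k_i-1/a_i|\le o(\eps)+C\eps^{2/3}\sqrt w=o(\Lambda).
\end{equation}

On $N_i$, the function $G=r\sin\psi-k_ir^2$ satisfies $G'=r(H-2k_i)\cos\psi$. It vanishes where $r=b$, and $G(\bar s)=\tau\eps-k_i\eps^2$. Integrating from $\bar s$ gives $|\sin\psi|\le C(\eps/r+\sqrt Q+|k_i|b)$. As $\eps^2|\log\eps|\le Cb^4$, it follows that
\[
\int_{N_i\cup D_i}\sin^2\psi\dd\mu\le CY.
\]
By \eqref{eq:cos}, $|1-(-1)^i\cos\psi|\le C\sin^2\psi$ on these pieces. Hence the areas of $N_i$ and $D_i$ both equal $\pi b^2+O(Y)$. Their contributions to the volume are $O(b^2\sqrt Y)=O(Y)$. Integrating $G'$ over $N_i$, we also get
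\[
\int_{N_i}(H-2k_i)\dd\mu=-2\pi(\tau\eps-k_i\eps^2)+O(\sqrt{QY}).
\]
On $N_i$, write $H-c_0=(H-2k_i)+(2k_i-c_0)$ and expand the square. With \eqref{eq:errors} and \eqref{eq:kiss}, we obtain
\begin{equation}\label{eq:expansion}
\H(f)-\sum_i\H(h_i)=Q-\pi\tau\eps\sum_i(2k_i-c_0)+o(\Lambda)=Q+2\pi\chi\eps+o(\Lambda).
\end{equation}
Moreover $\sum_i\H(h_i)\ge\Theta+cw-o(\Lambda)$. This is trivial if $c_0=0$, and otherwise it follows from Proposition \ref{prop:two} with $\mathcal E=O(Y)$. Computing as in \eqref{eq:expansion} with $c_0$ replaced by $0$ also bounds $\W$.

The sequence was arbitrary, so there are $c,d_1>0$ such that $d(f)\le d_1$ implies
\[
\H(f)\ge\Theta+c\Lambda,\qquad|\W(f)-8\pi|\le C\Lambda .
\]
We may also assume that $\rho_i$ is close to $a_i$ and that $N_i,D_i$ have length at most $Cb$.

If $\H\to\Theta$ in this set, then $\Lambda\to0$, and we may assume $\rho_i\to a_i'$. By \eqref{eq:length}, the profiles of $h_i$ subconverge uniformly and lose no length on the axis. By \eqref{eq:DLM}, each component of the limit off the axis is a semicircle of signed radius $a_i'$. The area shows that there is exactly one such component.
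\end{proof}

\subsection{The force through the neck}
Put $\Phi(s)=\int_0^s\xi r\cos\psi$ and $\varphi=\Phi(\bar s)$, so that $2\pi\varphi=\int_{S_1}\xi\nu_3\dd\mu$. Multiplying the formula for $\xi$ in \eqref{eq:flow} by $r\cos\psi$ and integrating gives
\begin{equation}\label{eq:first}
u'\cos\psi+u\psi'\sin\psi=\Big(\frac{u^2}2+\lambda_1\Big)\sin\psi+\frac{\lambda_2}2r-\frac\Phi r .
\end{equation}
For $\xi=0$ this is the first integral of Zheng and Liu \cite{ZL}.

\begin{lemma}\label{lem:sign}
If $f\in\mathcal C$ and $d(f)+\|\xi\|$ is small enough, then $\tau\varphi>0$.
\end{lemma}
\begin{proof}
Suppose $\tau\varphi\le0$ along a sequence with $d+\|\xi\|\to0$. Then $\varphi\to0$, and the multipliers are bounded by Lemma \ref{lem:lagr}. Fix a small $\eta>0$ and let $I_\pm=\{\eps\le\pm(s-\bar s)\le\eta\}$. There $|\Phi-\varphi|\le Cr\|\xi\|$. By \eqref{eq:cos} and \eqref{eq:first}, the function $U=u/\cos\psi$ satisfies
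\begin{equation}\label{eq:U}
U'=pU-\frac\varphi{r\cos^2\psi}+O(1)\quad\text{on }I_\pm,\qquad p=\tfrac12u\tan\psi .
\end{equation}
By Cauchy--Schwarz and Lemma \ref{lem:neck}(i),
\[
\int_{I_\pm}|p|\dd s\le C\|A\|\Big(\int_{I_\pm}u^2\dd\mu\Big)^{1/2}\le C\eta+o(1).
\]
The sign assumption gives $(\tau U)'\ge p\,\tau U-C$. The outer halves of $I_-$ and $I_+$ contain points where $H=2/a_1+o(1)$ and $H=2/a_2+o(1)$, respectively. Integrating from these points, we find for $U_\pm=U(\bar s\pm\eps)$ that
\[
\tau U_-\ge\tau(c_0-2/a_1)-C\eta-o(1),\qquad\tau U_+\le\tau(2/a_2-c_0)+C\eta+o(1).
\]
The first leading term exceeds the second by $2\chi>0$. For small $\eta$ we therefore have $|U_+-U_-|\ge cN$, where $N=1+|U_+|+|U_-|$. Along a subsequence, $U_\pm/N\to b_\pm$ with $b_+\ne b_-$.

Let $y(t)=u(\bar s+\eps t)/N$ and $\tilde r(t)=r(\bar s+\eps t)/\eps$. By \eqref{eq:U}, $y\to b_\pm t/\sqrt{1+t^2}$ uniformly for $1\le\pm t\le2$. On the other hand, by \eqref{eq:flow},
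\[
\tilde r^{-1}(\tilde ry')'+\eps^2\big(|A|^2-\tfrac12Hu\big)y=\eps^2(\lambda_1H+\lambda_2-\xi)/N .
\]
As functions of $t$, both $\eps H$ and $\eps\xi$ tend to zero in $L^2_{\rm loc}$. So, in $L^1_{\rm loc}$, the right side tends to $0$ and the coefficient of $y$ tends to $2(1+t^2)^{-2}$. By the mean value theorem, $(y,y')$ is bounded at some point of $[1,2]$. Hence $y$ subconverges in $C^1_{\rm loc}(\R)$ to a solution of the Jacobi equation of the catenoid. The function $t/\sqrt{1+t^2}$ solves this linear equation, so uniqueness gives $b_+=b_-$, a contradiction.
\end{proof}

Let $\mathcal J(f)=\int|f-\bar f|^2\dd\mu$, where $\bar f$ is the barycenter of the surface. Let $J_*(\A,\V)$ be its value on the pair of tangent spheres near $\gamma_*$ with the given area and volume. This is a smooth function. With a sign to be chosen, define
\[
\G=\pm\big(\mathcal J-J_*(\A,\V)\big)+(\A-A_0)^2+(\V-V_0)^2 .
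\]

\begin{lemma}\label{lem:G}
For a suitable choice of the sign, the following holds for $f\in\mathcal C$.
\begin{enumerate}[\upshape(i)]
\item For every $\eta>0$, we have $\G'(f)(\xi\nu)\le\eta\|\xi\|+C\|\xi\|^2$ if $d(f)$ is small enough.
\item There are $C_1,\theta_0,d_2>0$ such that for $d(f)\le d_2$ and $0\le\theta\le\theta_0$ there is $f^\theta\in\mathcal C$ with
\[
\G(f^\theta)=\G(f)-\theta,\qquad d(f^\theta)\le d(f)+C_1\theta,\qquad\H(f^\theta)\le\H(f)+C_1\theta\|\xi\|+C_1\theta^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\approx$ for equality up to $o(1)$ in $L^2(\mu)$ as $d\to0$. By Lemma \ref{lem:neck}(i), on $S_i$ we have $H\approx2/a_i$ and $f\approx(-1)^ia_ie_3-a_i\nu$. The $L^2$ gradient of $\mathcal J$ is therefore
\begin{equation}\label{eq:gradJ}
2\langle f-\bar f,\nu\rangle-H|f-\bar f|^2\approx6z_i\nu_3+\mathrm{const}_i\qquad\text{on }S_i,
\end{equation}
where $z_i\ne0$ is the height of the center of the $i$-th limit sphere above the barycenter. So the gradient of $\G$ is approximately $\pm$ a fixed linear combination of the four functions $1_{S_i}$ and $\nu_31_{S_i}$.

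(i) In the constrained case, $\xi$ is orthogonal to $1$ and $H$, and by translation invariance also to $\nu_3$. Since $a_1\ne a_2$, we get $\int_{S_i}\xi\dd\mu=o(1)\|\xi\|$ for $i=1,2$.

In the free case we use conformal invariance, as in \cite{KuSch}. It makes $\xi$ orthogonal to $\nu_3$, $\langle f,\nu\rangle$, and $\langle2zf-|f|^2e_3,\nu\rangle$. On $S_i$, the last two functions are approximately $(-1)^{i+1}z$ and $-2a_iz$, where $z\approx a_i((-1)^i-\nu_3)$. Since $a_1+a_2\ne0$, we get $\int_{S_i}\xi((-1)^i-\nu_3)\dd\mu=o(1)\|\xi\|$ for $i=1,2$.

In both cases $\int_{S_1}\xi\nu_3\dd\mu=-\int_{S_2}\xi\nu_3\dd\mu=2\pi\varphi$. Hence
\[
\G'(f)(\xi\nu)=\pm c_1\varphi+o(1)\|\xi\|
\]
for a fixed $c_1\in\R$. Choose the sign so that $\pm c_1\tau\le0$. If $\|\xi\|$ is below a fixed small number, (i) follows from Lemma \ref{lem:sign}. Otherwise it follows from $|\G'(f)(\xi\nu)|\le C\|\xi\|$.

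(ii) By \eqref{eq:gradJ}, the gradients of $\A,\V,\mathcal J$ are linearly independent on the limit spheres. Choose $X_1,X_2,X_3\in C_c^\infty$, supported off the axis and equivariant under the rotations and reflections fixing it, on which these first variations form an invertible matrix. Remark \ref{rem:deform} also applies to $\mathcal J$. So the inverse function theorem gives, uniformly for small $d$, a curve $f^\theta=f+\sum s_i(\theta)X_i\circ f$ with constant area and volume and with $\mathcal J(f^\theta)=\mathcal J(f)\mp\theta$. The functions $s_i$ and $\H(f^\theta)$ are uniformly bounded in $C^2$. As area and volume are constant, the derivative of $\H(f^\theta)$ at $0$ is $-\frac12\int\xi\langle\nu,\partial_\theta f^\theta\rangle\dd\mu$. The claim follows.
\end{proof}

\subsection{Choice of the initial datum}

\begin{proof}[Proof of Theorems \ref{thm:sharp} and \ref{thm:willmore}]
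Choose $0<d_0\le\min\{d_1,d_2\}$ so that on $\mathcal U=\{f\in\mathcal C:d(f)\le d_0\}$ the functional $\G$ is bounded, $\D$ is bounded below, and Lemma \ref{lem:G}(i) holds with $\eta=1/(16C_1)$. For $\alpha>0$ put
\[
\mathcal F_\alpha=\H+\alpha\G,\qquad\mathcal S_\alpha=\Big\{f\in\mathcal U:\mathcal F_\alpha(f)\le\inf_{\mathcal U}\mathcal F_\alpha+\alpha^3\Big\}\ne\emptyset .
\]

We claim that $\sup_{\mathcal S_\alpha}d\to0$ as $\alpha\to0$. Lemmas \ref{lem:exist} and \ref{lem:neck} give $\inf_{\mathcal U}\mathcal F_\alpha\le\Theta$. Since $\H>\Theta$ on $\mathcal U$, every $f\in\mathcal S_\alpha$ satisfies
\begin{equation}\label{eq:S}
\H(f)\le\Theta+C\alpha,\qquad\G(f)\le\alpha^2 .
\end{equation}
By Proposition \ref{prop:barrier}, any sequence of such surfaces with $\alpha\to0$ has $\W\to8\pi$ and subconverges to a pair of tangent spheres. The functionals $\A,\V,\mathcal J$ pass to this limit, on which $\G=(\A-A_0)^2+(\V-V_0)^2\le0$. So the limit is $\gamma_*$, and the claim follows.

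Fix $\alpha$ small, so that $d\le d_0/2$ on $\mathcal S_\alpha$. Let $f\in\mathcal S_\alpha$ and $\theta=\alpha^{3/2}$. Then $f^\theta\in\mathcal U$, and therefore
\[
-\alpha^3\le\mathcal F_\alpha(f^\theta)-\mathcal F_\alpha(f)\le C_1\theta\|\xi\|+C_1\theta^2-\alpha\theta .
\]
Thus $\|\xi\|\ge\alpha/(2C_1)$ on $\mathcal S_\alpha$ if $\alpha$ is small.

Start the flow at any $f_0\in\mathcal S_\alpha$. Whenever $f(t)\in\mathcal S_\alpha$, Lemma \ref{lem:G}(i) gives
\[
\frac{\mathrm d}{\mathrm dt}\mathcal F_\alpha(f(t))\le-\frac12\|\xi\|^2+\frac{\alpha}{16C_1}\|\xi\|+C\alpha\|\xi\|^2\le-\frac14\|\xi\|^2\le-\frac{\alpha^2}{16C_1^2}.
\]
The function $d(f(t))$ is continuous, and it is at most $d_0/2$ on $\mathcal S_\alpha$. So the flow stays in $\mathcal S_\alpha$ on all of $[0,T)$. As $\mathcal F_\alpha$ can drop there by at most $\alpha^3$, we conclude
\[
T\le16C_1^2\alpha<\infty .
\]
The curvature is unbounded on $[0,T)$, by Proposition \ref{prop:dich} in the constrained case and by the life-span theorem of \cite{KS02} in the free case. Finally, \eqref{eq:S} gives $\H(f_0)<\Theta+\delta$ for small $\alpha$.
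\end{proof}

\end{document}
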